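\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Conjecture}[theorem]{Conjecture}
\newtheorem{Claim}[theorem]{Claim}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\ubd}{\overline{\dim}_B}
\DeclareMathOperator{\diam}{diam}

\title{Counterexamples to the Feng--Huang--Rao conjecture\\ on affine embeddings of Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F,E\subseteq \R^d$ be totally disconnected self similar sets. Feng, Huang and Rao conjectured that if $E$ contains an affine copy of $F$, then every contraction ratio of $F$ is a product of non-negative rational powers of the contraction ratios of $E$. We disprove this conjecture in every dimension. On the line, five explicit maps with ratios $\frac12,\frac16,\frac1{18}$ generate a Cantor set that contains a homothetic copy of every compact set of sufficiently small box dimension. For every $d\geq 1$ and $s<1$, we construct a totally disconnected self similar set in $\R^d$ that contains a homothetic copy of every compact set of upper box dimension less than $s$. Consequently, every self similar set $F$ with $\dim F<1$ occurs in a counterexample.

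Our sets $E$ are generated by maps $x\mapsto (x+a)/q$ with $a\in\Z^d$ and $q\in\mathbb{N}$, and they have full dimension. We show that within this class full dimension is necessary. If $E$ is generated by such maps, with arbitrary overlaps, and $\dim E<d$, then the conclusion of the conjecture holds for every $F$ that does not lie in a hyperplane.
\end{abstract}

\tableofcontents

\section{Introduction}
Given compact sets $F,E\subseteq\R^d$, an affine embedding of $F$ into $E$ is a map $g(x)=Ax+u$, with $A$ invertible, for which $g(F)\subseteq E$. We write $\mathcal{E}(F,E)$ for the set of these maps. When $F$ and $E$ are self similar Cantor sets, a single embedding has been expected to force an arithmetic relation between the scales of the two constructions. Feng, Huang and Rao \cite{FHR} made this expectation precise. Their conjecture has guided the subject since, including the paper of Algom \cite{AlgomPlane} that is our starting point.

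We have two goals. The first is to show that the conjecture is false. A self similar Cantor set can contain a copy of every compact set of box dimension less than $0.99$, and an embedding into such a set carries no arithmetic information at all. The second goal is to locate the failure. In the class of systems to which our examples belong, we prove the conjectured relation, with no separation condition, whenever the target has less than full dimension and the embedded set spans $\R^d$.

\textbf{Standing assumptions} An iterated function system (IFS) is a finite family of contracting similarities of $\R^d$, and a self similar set is the attractor of an IFS. Self similar sets are assumed to have more than one point. We write $\dim$ for Hausdorff dimension, $\ubd$ for upper box dimension, $\Leb$ for Lebesgue measure, and $P_1,\dots,P_d:\R^d\to\R$ for the coordinate projections.

\subsection{The conjecture of Feng, Huang and Rao}
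Let $F$ be generated by $\Phi=\{\phi_i\}_{i=1}^l$, with contraction ratios $\alpha_i$, and let $E$ be generated by $\Psi=\{\psi_j\}_{j=1}^m$, with contraction ratios $\beta_j$.

\begin{Conjecture}[{\cite[Conjecture 1.2]{FHR}}]\label{conj}
If $F$ and $E$ are totally disconnected and $\mathcal{E}(F,E)\neq\emptyset$, then each $\alpha_i$ can be written as
\begin{equation}\label{eq relation}
\alpha_i=\prod_{j=1}^m\beta_j^{t_{i,j}},\qquad t_{i,j}\in\Q,\quad t_{i,j}\geq 0 .
\end{equation}
\end{Conjecture}

Much evidence has been collected for this statement. Feng, Huang and Rao proved it when $\Psi$ has a uniform contraction ratio and strong separation and $\dim E<\frac12$, and also for certain Pisot systems on the line. Algom \cite{AlgomLine,AlgomPlane} treated cases in which $\dim E-\dim F$ is small, on the line and in the plane. The solutions of Furstenberg's intersection conjecture by Shmerkin \cite{Shmerkin} and Wu \cite{Wu} settle the case $d=1$ for separated systems $\Psi$ with a uniform ratio. For non-uniform ratios, Feng and Xiong \cite{FengXiong} and S.~Baker \cite{SBaker} dealt with targets of small dimension. Algom, Hochman and Wu \cite{AHW} obtained \eqref{eq relation}, without the sign condition, for strongly separated sets on the line with algebraic ratios, and for almost all ratios. Most recently, Shmerkin and Usuki \cite{SU} strengthened these results to slicing bounds, under the open set condition and a Diophantine condition on the ratios.

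All of these results place a separation condition on $\Psi$. The conjecture asks only that $E$ be totally disconnected.

\subsection{Self similar Cantor sets that contain all small sets}
We begin with an explicit example.

\begin{theorem}\label{thm five}
Let $E\subseteq[0,1]$ be the attractor of the IFS
\begin{equation}\label{eq five}
x\mapsto\frac{x}{2},\qquad x\mapsto\frac{x+1}{6},\qquad x\mapsto\frac{x+3}{6},\qquad x\mapsto\frac{x+5}{6},\qquad x\mapsto\frac{x+3}{18}.
\end{equation}
Then $E$ is totally disconnected, and it contains a homothetic copy of every compact set $F\subseteq\R$ with $\ubd F<\frac{1}{4000}$.
\end{theorem}

For instance, $F$ may be the attractor of $\{\alpha x,\ \alpha x+1-\alpha\}$ with $\alpha=5^{-2000}$. This $\alpha$ is not a product of rational powers of $2$ and $3$, so Conjecture \ref{conj} is false.

The small constant reflects only the small number of maps. Call an IFS on $\R^d$ \emph{integral} if each of its maps has the form
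\begin{equation*}
x\mapsto\frac{x+a}{q},\qquad a\in\Z^d,\quad q\in\{2,3,\dots\},
\end{equation*}
and call the numbers $q$ its denominators. Our main result is the following.

\begin{theorem}\label{thm main}
Let $d\geq1$ and $0<s<1$, and let $p_0,p_1,\dots,p_d$ be distinct primes. There is an integral IFS on $\R^d$, whose denominators are products of powers of these primes, such that its attractor $E$ is totally disconnected and has the following properties for every compact set $F\subseteq\R^d$.
\begin{enumerate}
\item If $\ubd F<s$, then for every matrix $A$ of sufficiently small norm,
\begin{equation*}
\Leb\big(\{u\in\R^d: A(F)+u\subseteq E\}\big)>0 .
\end{equation*}
\item If $\ubd P_i(F)<s$ for all $1\leq i\leq d$, then the same holds for every diagonal matrix $A$ of sufficiently small norm.
\end{enumerate}
\end{theorem}

In part (1), $\mathcal{E}(F,E)$ therefore has positive measure in the affine group. Since the primes are at our disposal, the conjecture fails for a prescribed set $F$, whatever its ratios are.

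\begin{Corollary}\label{cor}
Let $F\subseteq\R^d$ be a self similar set with $\dim F<1$, or more generally with $\ubd P_i(F)<1$ for all $i$. Then $F$ is totally disconnected, and it has a homothetic copy inside a totally disconnected self similar set $E$ for which none of the $\alpha_i$ is a product of rational powers of the $\beta_j$.
\end{Corollary}

The more general hypothesis covers the $d$-fold product of any central Cantor set. So $F$ may be strongly separated and have dimension arbitrarily close to $d$.

The sets $E$ above have positive measure and empty interior, as do the planar self similar sets of Cs\"ornyei, Jordan, Pollicott, Preiss and Solomyak \cite{CJPPS}. Positive measure does not by itself produce embeddings: it follows from a theorem of Bourgain \cite{Bourgain} that for every self similar $F\subseteq\R$, some compact set of positive measure contains no affine copy of $F$. The embeddings come from a quantitative bound on the gaps. For $d=1$, the gaps of the set in Theorem \ref{thm main} are dense, and yet they are covered by intervals $J$ with $\sum|J|^{1-s}<1$.

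\subsection{Targets of less than full dimension}
Our second result shows that an integral IFS can give a counterexample, with $F$ spanning $\R^d$, only if its attractor has full dimension.

\begin{theorem}\label{thm positive}
Let $E\subseteq\R^d$ be generated by an integral IFS $\Psi$, and suppose that $\dim E<d$. Let $F\subseteq\R^d$ be a self similar set that is not contained in an affine hyperplane. If $\mathcal{E}(F,E)\neq\emptyset$, then \eqref{eq relation} holds for every $i$.
\end{theorem}

Here $\Psi$ may have arbitrary overlaps, and $E$ need not be totally disconnected. The ratios, rotations and overlaps of $\Phi$ are also arbitrary, so no Diophantine condition is imposed on the $\alpha_i$. Neither hypothesis on the sets can be removed. Theorem \ref{thm main} shows this for $\dim E<d$. Placing the example of Theorem \ref{thm five} on a coordinate axis of the plane shows it for the hypothesis on $F$.

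Our examples rely on overlaps and on multiplicatively independent ratios in $\Psi$. They do not bear on the conjecture under a separation condition, or on its special case in which $\Psi$ has a uniform ratio. We also do not know whether Theorem \ref{thm positive} holds for every IFS $\Psi$, even for $d=1$.

\subsection{Methods and tools}
\subsubsection{Covering congruences and oriented percolation}
Consider the IFS \eqref{eq five} and a point $x\in[0,1)$. For each integer $Q$, at most one cylinder map of ratio $1/Q$ sends $[0,1)$ to an interval containing $x$. The integers $Q=2^n3^b$ for which there is such a map form a cluster in the lattice of pairs $(n,b)$. The cluster grows from $(0,0)$ by a local rule, and if it is infinite then $x\in E$. This is an oriented percolation problem, with strong dependence between the sites.

The first four maps in \eqref{eq five} correspond to a covering system of congruences: every integer is $0$ modulo $2$, or else $1$, $3$ or $5$ modulo $6$. Because of this, no hole can open inside an occupied interval of sites, and it suffices to follow its two endpoints. Each endpoint is driven by a piecewise linear expanding map and can be studied on its own. The fifth map makes the right endpoint faster than the left one on average. So the set of $x$ for which they cross at time $n$ has exponentially small measure. On the other hand, the digits are chosen so that the cluster dies when $x$ lies just to the right of a positive triadic rational. This gives a dense set of gaps.

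For Theorem \ref{thm main} we add maps that make long jumps in the lattice. We also assign a different prime to each coordinate, so that every coordinate projection of $E$ is nowhere dense.

Following the endpoints of a cluster is a classical device in oriented percolation; see Durrett \cite{Durrett}. Semigroups of affine maps arising from covering systems were studied by Shamazov and Talambutsa \cite{ST}, in connection with the density of their integer orbits.

\subsubsection{Fourier decay and linear forms in logarithms}
For Theorem \ref{thm positive} we work modulo $\Z^d$. Every point of $E$ stays in $E$ modulo $\Z^d$ along some sequence of multiplications by denominators of $\Psi$. If $\dim E<d$, this is unlikely for a random point of $g(F)$, provided the relevant Fourier coefficients are small. A theorem of Khalil \cite{Khalil} says that they are small outside a sparse set of frequencies. If \eqref{eq relation} fails, A.~Baker's theorem shows that no sequence of multipliers can meet this sparse set most of the time.

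Harmonic analysis was already applied to Pisot targets in \cite{FHR}, and Baker's theorem was brought to this problem in \cite{AHW}. The idea of estimating Fourier coefficients after conditioning on a cylinder comes from Hochman's proof of Host's theorem \cite{Hochman}.

\textbf{Organization} Section \ref{sec prelim} contains two elementary lemmas and the results that we quote. Theorem \ref{thm main} and Corollary \ref{cor} are proved in Section \ref{sec main}, and Theorem \ref{thm five} in Section \ref{sec five}. The proofs of these two theorems use only the elementary lemmas. Theorem \ref{thm positive} is proved in Section \ref{sec positive}.

\section{Preliminaries}\label{sec prelim}
\subsection{Self similar sets and integral systems}
A composition of $n$ maps of an IFS is a cylinder map of generation $n$, and the image of the attractor under it is a cylinder of generation $n$. The identity is the cylinder map of generation $0$. The Hausdorff and box dimensions of a self similar set coincide, with no separation condition \cite{Falconer}. We write $X^{(\rho)}$ for the $\rho$-neighbourhood of a set $X$. Integer parts $\lfloor\cdot\rfloor$, fractional parts $\{\cdot\}$ and residues of vectors are taken coordinatewise.

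Let $\Psi$ be an integral IFS with attractor $E$, and fix $x\in[0,1)^d$. We say that a positive integer $Q$ is \emph{reached} if
\begin{equation*}
y\mapsto\frac{y+\lfloor Qx\rfloor}{Q}
\end{equation*}
is a cylinder map of $\Psi$. The integer $1$ is always reached.

\begin{Lemma}\label{lem reached}
The following two statements hold.
\begin{enumerate}
\item Let $a\in\{0,\dots,q-1\}^d$ be the residue of $\lfloor qQx\rfloor$ modulo $q$. If $Q$ is reached and $y\mapsto (y+a)/q$ belongs to $\Psi$, then $qQ$ is reached.
\item If arbitrarily large integers are reached, then $x\in E$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We have $\lfloor qQx\rfloor=q\lfloor Qx\rfloor+a$, and $a=\lfloor q\{Qx\}\rfloor$. Part (1) follows by composing the two maps. If $Q$ is reached then $(E+\lfloor Qx\rfloor)/Q\subseteq E$, so the distance from $x$ to $E$ is $O(1/Q)$. This gives part (2).
\end{proof}

\subsection{Sets with small gaps}
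Let $0<s<1$. We call a set $G\subseteq[0,1)$ \emph{$s$-fat} if $\Leb(G)>0$ and $G=[0,1)\setminus\bigcup_{J\in\mathcal{J}}J$, where $\mathcal{J}$ is a countable family of non-degenerate subintervals of $[0,1)$ with
\begin{equation*}
\sum_{J\in\mathcal{J}}|J|^{1-s}<\infty .
\end{equation*}
The next lemma is a standard random translation argument.

\begin{Lemma}\label{lem fat}
Let $G$ be $s$-fat, and let $K\subseteq\R^k$ be a non-empty compact set with $\ubd K<s$. For every linear map $f:\R^k\to\R$ of sufficiently small norm, there is a set of $u\in\R$ of positive measure for which $f(K)+u\subseteq G$.
\end{Lemma}
\begin{proof}
We may assume that $0\in K$ and $\|f\|\leq1$. Put $\lambda=\|f\|\cdot\diam K$, so that $f(K)\subseteq[-\lambda,\lambda]$. There is a constant $C$ such that, for every $0<\rho\leq1$, the set $K$ is covered by at most $C\rho^{-s}$ sets of diameter at most $\rho$. The same is then true of $f(K)$. Taking $\rho=|J|$ gives
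\begin{equation*}
\Leb\big((J-f(K))\setminus J\big)\leq\min\{2C|J|^{1-s},\,2\lambda\}\qquad\text{for all }J\in\mathcal{J}.
\end{equation*}
If $u\in G\cap[\lambda,1-\lambda)$ lies in none of the sets $J-f(K)$, then $f(K)+u\subseteq G$. The set of such $u$ has measure at least
\begin{equation*}
\Leb(G)-2\lambda-\sum_{J\in\mathcal{J}}\min\{2C|J|^{1-s},\,2\lambda\}.
\end{equation*}
By dominated convergence, this tends to $\Leb(G)>0$ as $\lambda\to0$.
\end{proof}

\subsection{Fourier decay outside a sparse set of frequencies}
The rest of this section is needed only for Theorem \ref{thm positive}. A measure $\eta$ on $\R^d$ is \emph{uniformly affinely non-concentrated} if there is a function $\vartheta$, with $\vartheta(t)\to0$ as $t\to0$, such that
\begin{equation*}
\eta\big(W^{(t\rho)}\cap B(x,\rho)\big)\leq\vartheta(t)\,\eta(B(x,\rho))
\end{equation*}
for all $x$ in the support of $\eta$, all $t>0$ and $0<\rho\leq1$, and all affine hyperplanes $W$. We write $\hat\eta(\xi)=\int e^{-2\pi i\langle\xi,x\rangle}d\eta(x)$. The following theorem extends results of Kaufman \cite{Kaufman} and Tsujii \cite{Tsujii} on the line.

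\begin{theorem}[{Khalil \cite[Corollary 1.8]{Khalil}}]\label{thm khalil}
Let $\eta$ be a compactly supported, uniformly affinely non-concentrated probability measure on $\R^d$. For every $\epsilon>0$ there are $\tau,C>0$ such that, for all $T\geq1$,
\begin{equation*}
\Leb\big(\{\xi\in\R^d:\|\xi\|\leq T,\ |\hat\eta(\xi)|>T^{-\tau}\}\big)\leq CT^\epsilon .
\end{equation*}
\end{theorem}

Call an IFS $\{f_0,\dots,f_d\}$ on $\R^d$ \emph{simplicial} if its maps have a common contraction ratio, its $d+1$ first generation cylinders are pairwise disjoint, and no affine hyperplane meets all of these cylinders. Its natural measure gives mass $(d+1)^{-n}$ to each cylinder of generation $n$.

\begin{Lemma}\label{lem radii}
Let $\eta$ be the natural measure of a simplicial IFS. For every $\epsilon>0$ there is $\delta>0$ such that, for all large $T$, the set
\begin{equation*}
\mathcal{R}_T=\{\|\xi\|:\ \xi\in\R^d,\ \|\xi\|\leq T,\ |\hat\eta(\xi)|>T^{-\delta}\}
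\end{equation*}
is covered by at most $T^\epsilon$ intervals of length $1$.
\end{Lemma}
\begin{proof}
Let $F$ be the attractor and $\alpha$ the common ratio. By compactness there is $c>0$ such that every hyperplane is at distance more than $c$ from some first generation cylinder. By self similarity, given a hyperplane $W$, every cylinder of generation $n$ contains a cylinder of generation $n+1$ at distance more than $c\alpha^n$ from $W$. Iterating, we find that for every cylinder $Z$ of generation $n$ and every $k\geq 1$,
\begin{equation*}
\eta\big(Z\cap W^{(c\alpha^{n+k})}\big)\leq\Big(\frac{d}{d+1}\Big)^k\eta(Z).
\end{equation*}
Given $x\in F$ and $0<\rho\leq1$, let $n\geq 0$ be minimal with $\alpha^n\diam F<\rho$. Then $\alpha^n$ is comparable to $\rho$. The ball $B(x,\rho)$ contains a cylinder of generation $n$, and by strong separation it meets a bounded number of them. Hence $\eta$ is uniformly affinely non-concentrated.

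Let $\tau$ be given by Theorem \ref{thm khalil} for $\epsilon/2$, and put $\delta=\min\{\tau/2,\epsilon/(4d)\}$. Let $\Xi$ be a maximal $\frac12$-separated subset of $\{\xi:\|\xi\|\leq T,\ |\hat\eta(\xi)|>T^{-\delta}\}$. Since $\hat\eta$ is Lipschitz, each point of $\Xi$ is the centre of a ball of radius comparable to $T^{-\delta}$ on which $|\hat\eta|>T^{-\delta}/2$. For large $T$ these balls are disjoint, they lie in $B(0,2T)$, and $T^{-\delta}/2>(2T)^{-\tau}$. Therefore $|\Xi|=O(T^{\epsilon/2+d\delta})$, which is at most $T^\epsilon$ for large $T$. The intervals of length $1$ centred at the norms of the points of $\Xi$ cover $\mathcal{R}_T$.
\end{proof}

\subsection{Linear forms in logarithms}
\begin{theorem}[{A.~Baker \cite[Theorem 3.1]{Baker}}]\label{thm baker}
Given integers $q_1,\dots,q_m\geq2$, there is $C_0>0$ with the following property. If $B\geq2$ and $b_1,\dots,b_m$ are integers of absolute value at most $B$, then $\sum_j b_j\log q_j$ is either zero or at least $B^{-C_0}$ in absolute value.
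\end{theorem}

\section{Proof of Theorem \ref{thm main} and of Corollary \ref{cor}}\label{sec main}
\textbf{Overview} We define an IFS depending on two integers $N$ and $r$, and show that its attractor $E$ is always totally disconnected. We then show that for suitable $N$ and $r$ there is an $s$-fat set $G$ with $G^d\subseteq E$. The embeddings are provided by Lemma \ref{lem fat}.

\medskip
\textbf{Step 1 - the IFS} Let $p_1,\dots,p_d$ be distinct primes, let $N\geq2$ be an integer divisible by none of them, and let $r\geq2$ be an integer. Write $\Pi=p_1\cdots p_d$, and $p^v=p_1^{v_1}\cdots p_d^{v_d}$ for $v\in\Z^d$. For $v\in\{0,\dots,r\}^d$ put
\begin{equation*}
q(v)=Np^v,\qquad q_i(v)=q(v)/p_i^{v_i}\quad(1\leq i\leq d).
\end{equation*}
Thus $q_i(v)$ is a multiple of $N$, a divisor of $q(v)$, and coprime to $p_i$. Let $\Psi$ consist of all maps
\begin{equation*}
x\mapsto\frac{x+a}{q(v)},\qquad v\in\{0,\dots,r\}^d,\quad a\in\{0,\dots,q(v)-1\}^d,
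\end{equation*}
such that
\begin{equation}\label{eq admissible}
v_i=0\iff q_i(v)\mid a_i\qquad\text{for every }1\leq i\leq d.
\end{equation}
These maps send $[0,1]^d$ into itself, so the attractor $E$ lies in $[0,1]^d$. For $d=1$, the IFS consists of $x/N$ and the maps $(x+a)/(Np_1^v)$ with $1\leq v\leq r$, $0\leq a<Np_1^v$ and $N\nmid a$.

\medskip
\textbf{Step 2 - $E$ is totally disconnected}
\begin{Claim}\label{claim gaps}
For every choice of parameters as in Step 1, none of the sets $P_i(E)$ contains a non-degenerate interval. Hence $E$ is totally disconnected.
\end{Claim}
\begin{proof}
Fix $i$ and put $K=P_i(E)\subseteq[0,1]$. Then $K$ is the union of the sets $(K+a_i)/q(v)$, over the finitely many pairs $(v,a)$ that define $\Psi$. Let $Z$ be the set of positive numbers in $\Z[1/p_i]$ that are limits of strictly decreasing sequences in $K$. Note that $Z\subseteq(0,1)$. If $K$ contained an interval then $Z$ would be non-empty, so it suffices to show that $Z=\emptyset$.

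Suppose not. Among the elements of $Z$ with the smallest denominator, let $\xi$ be the largest. For some pair $(v,a)$, the point $\xi$ is the limit of a strictly decreasing sequence in $(K+a_i)/q(v)$. So
\begin{equation*}
\xi'=q(v)\xi-a_i\in Z\cup\{0\}.
\end{equation*}

If $v_i=0$, then $q(v)=q_i(v)$ divides $a_i$ by \eqref{eq admissible}, so $a_i=0$. Then $\xi'=q(v)\xi$ is larger than $\xi$ and has the same denominator. This contradicts the choice of $\xi$.

If $v_i\geq1$, then the denominator of $\xi'$ is smaller than that of $\xi$, so $\xi'=0$. Writing $\xi=k/p_i^n$, we get $p_i^na_i=kq(v)$. Since $q_i(v)$ divides $q(v)$ and is coprime to $p_i$, it divides $a_i$. This contradicts \eqref{eq admissible}.

Finally, a connected subset of $E$ projects to a single point in each coordinate, so it is a single point.
\end{proof}

\textbf{Step 3 - a covering property} The next claim says that the congruence classes $a$ modulo $q(v)$ appearing in $\Psi$ cover $\Z^d$, usually with much freedom in the choice of $v$.

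\begin{Claim}\label{claim cover}
Let $w\in\Z^d$, and let $U=\{i: N\nmid w_i\}$. Choose $v_i\in\{1,\dots,r\}$ arbitrarily for $i\in U$. Then one can choose $v_i\in\{0,1\}$ for $i\notin U$ so that $x\mapsto(x+a)/q(v)$ belongs to $\Psi$, where $a$ is the residue of $w$ modulo $q(v)$.
\end{Claim}
\begin{proof}
Since $q_i(v)$ divides $q(v)$, we need to arrange that $v_i=0\iff q_i(v)\mid w_i$ for every $i$. For $i\in U$ both sides are false, whatever the other coordinates of $v$ are, because $N$ divides $q_i(v)$.

Start with $v_i=0$ for all $i\notin U$. As long as there is an index $i$ with $v_i=0$ and $q_i(v)\nmid w_i$, change that $v_i$ to $1$. Such a change replaces each number $q_k(v)$ by a multiple of itself, so a relation $q_k(v)\nmid w_k$ remains true once it holds. The process stops after at most $d$ changes, and the final $v$ is as required.
\end{proof}

\textbf{Step 4 - the set $G$} A \emph{chain of length $n\geq 1$} is a sequence of integers $Q_0,\dots,Q_n$ such that $Q_0=p^e$ for some $e\in\{0,\dots,n\}^d$, and each quotient $Q_t/Q_{t-1}$ equals $q(v)$ for some $v\in\{0,\dots,r\}^d$. Let $B_n$ be the set of $y\in[0,1)$ for which some chain of length $n$ satisfies
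\begin{equation}\label{eq bad}
\big|\{1\leq t\leq n:\ N\nmid\lfloor Q_ty\rfloor\}\big|<\frac nr .
\end{equation}
Put $G=[0,1)\setminus\bigcup_{n\geq1}B_n$.

\begin{Claim}\label{claim fat}
If $\frac1r<1-s$ and $N$ is large enough in terms of $d,r,s$ and $\Pi$, then $G$ is $s$-fat.
\end{Claim}
\begin{proof}
There are at most $(n+1)^d(r+1)^{dn}\leq(2r+2)^{dn}$ chains of length $n$, and at most $2^n$ possibilities for the set $I$ of times counted in \eqref{eq bad}. Fix a chain and a set $I$ with $|I|<n/r$, and consider the points $y$ that give rise to this $I$. The integer $\lfloor Q_ny\rfloor$ determines all the $\lfloor Q_ty\rfloor$, so these points form a union of intervals $[k/Q_n,(k+1)/Q_n)$. Let us count them.

The integer $\lfloor Q_0y\rfloor$ takes at most $Q_0\leq\Pi^n$ values. Given $\lfloor Q_{t-1}y\rfloor$, the integer $\lfloor Q_ty\rfloor$ lies in a block of $Q_t/Q_{t-1}\leq N\Pi^r$ consecutive integers. If $t\notin I$ it must be a multiple of $N$, which leaves at most $\Pi^r$ values. So there are at most $\Pi^{(r+1)n}N^{n/r}$ intervals, each of length $1/Q_n\leq N^{-n}$.

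Thus $B_n$ is a union of at most $C^nN^{n/r}$ intervals of length at most $N^{-n}$, where $C=2(2r+2)^d\Pi^{r+1}$ does not depend on $N$. Let $\mathcal{J}$ be the family of all these intervals, for all $n$. Then
\begin{equation*}
\sum_{J\in\mathcal{J}}|J|\leq\sum_{J\in\mathcal{J}}|J|^{1-s}\leq\sum_{n\geq1}\big(CN^{\frac1r-(1-s)}\big)^n .
\end{equation*}
The right hand side is less than $1$ when $N$ is large.
\end{proof}

\textbf{Step 5 - $E$ contains $G^d$} Fix $x\in G^d$ and $n\geq1$. We show that $(N\Pi)^n$ is reached. Since $n$ is arbitrary, Lemma \ref{lem reached} then gives $x\in E$. The plan is to walk backwards from $(N\Pi)^n$, and to use the freedom in Claim \ref{claim cover} to steer towards $1$.

We define vectors $e^n,e^{n-1},\dots,e^0$ with non-negative integer entries, and set
\begin{equation*}
Q_t=(N\Pi)^t\,p^{e^t}.
\end{equation*}
Let $e^n=0$. Suppose that $t\geq1$ and that $e^t$ has been defined. Apply Claim \ref{claim cover} to $w=\lfloor Q_tx\rfloor$, with the choice
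\begin{equation*}
v_i=\min\{r,\ e_i^t+1\}\qquad\text{whenever }N\nmid w_i .
\end{equation*}
Call the resulting vector $v^t$, and put
\begin{equation}\label{eq excess}
e_i^{t-1}=e_i^t+1-v_i^t\qquad(1\leq i\leq d).
\end{equation}
In all cases $0\leq v^t_i\leq e^t_i+1$, so $0\leq e_i^{t-1}\leq e_i^t+1$. Moreover, $Q_t=q(v^t)Q_{t-1}$. By Claim \ref{claim cover} and Lemma \ref{lem reached}, if $Q_{t-1}$ is reached then so is $Q_t$. It remains to prove that $e^0=0$, since then $Q_0=1$ is reached.

For each $k$, let $\tau_k$ be the least $t\geq0$ with $e_k^t=0$. Then $e_k^0\leq\tau_k$ by \eqref{eq excess}. Choose $i$ such that $\tau=\tau_i$ is maximal, and suppose that $\tau\geq1$. All entries of $e^0$ are at most $\tau$, so $Q_0,\dots,Q_\tau$ is a chain of length $\tau$. Since $x_i\notin B_\tau$, there are at least $\tau/r$ times $1\leq t\leq\tau$ with $N\nmid\lfloor Q_tx_i\rfloor$. At each of these times $e_i^{t-1}>0$, by the minimality of $\tau_i$. Hence $v_i^t\neq e_i^t+1$, and so $v_i^t=r$. Summing \eqref{eq excess}, we obtain
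\begin{equation*}
e_i^0=\tau-\sum_{t=1}^\tau v_i^t\leq\tau-r\cdot\frac\tau r=0 .
\end{equation*}
This contradicts $\tau_i\geq1$. Therefore all the $\tau_k$ vanish, that is, $e^0=0$.

\medskip
\textbf{Step 6 - Proof of Theorem \ref{thm main}} Choose $r$ with $\frac1r<1-s$, and let $N$ be a power of $p_0$ that is large enough for Claim \ref{claim fat}. Then $E$ is totally disconnected, and it contains $G^d$ for an $s$-fat set $G$.

For part (1), apply Lemma \ref{lem fat} to $K=F$ and to each of the maps $P_i\circ A$. If $\|A\|$ is small, we obtain sets $U_1,\dots,U_d\subseteq\R$ of positive measure such that
\begin{equation*}
A(F)+u\subseteq G^d\subseteq E\qquad\text{for all }u\in U_1\times\dots\times U_d .
\end{equation*}
For part (2), obtain $U_i$ by applying the lemma to $K=P_i(F)$ and to multiplication by the $i$-th diagonal entry of $A$. \hfill{$\Box$}

\medskip
\textbf{Proof of Corollary \ref{cor}} If $\dim F<1$ then $\ubd P_i(F)\leq\ubd F=\dim F<1$, so we may work with the more general hypothesis. No $P_i(F)$ contains an interval, so $F$ is totally disconnected.

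Suppose that some positive integer power of $\alpha_i$ is rational. The set of primes dividing its numerator or denominator is finite, non-empty, and independent of the power chosen. Pick $p_0,\dots,p_d$ outside all of these sets, and pick $s<1$ larger than every $\ubd P_i(F)$. The set $E$ given by Theorem \ref{thm main} contains a homothetic copy of $F$. If $\alpha_i$ were a product of rational powers of the $\beta_j$, then some positive integer power of $\alpha_i$ would be a rational number composed of $p_0,\dots,p_d$. This contradicts the choice of the primes. \hfill{$\Box$}

\section{Proof of Theorem \ref{thm five}}\label{sec five}
\textbf{Overview} The five maps \eqref{eq five} belong to the IFS of Section \ref{sec main} with $d=1$, $N=2$, $p_1=3$ and $r=2$. So their attractor $E$ is totally disconnected, by Claim \ref{claim gaps}. By Lemma \ref{lem fat}, it remains to find an $s$-fat subset of $E$ for $s=\frac1{4000}$. The counting in Claim \ref{claim fat} is too wasteful when $N=2$, and we replace it by a large deviation estimate for the two endpoints of the cluster.

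\medskip
\textbf{Step 1 - the two endpoints} Let $\chi$ and $\omega$ be the indicator functions of $[\frac12,1)+\Z$ and $[\frac16,\frac29)+\Z$, respectively. Note that $\omega(y)\leq\chi(3y)$. Put
\begin{equation*}
\zeta(y)=\chi(3y)+\omega(y)\in\{0,1,2\}.
\end{equation*}
For $x\in[0,1)$ define $L_0=R_0=0$ and
\begin{equation}\label{eq edges}
L_{n+1}=L_n+\chi(2^n3^{L_n}x),\qquad R_{n+1}=R_n+\zeta(2^n3^{R_n}x).
\end{equation}
Let
\begin{equation*}
G=\{x\in[0,1):\ L_n(x)\leq R_n(x)\text{ for all }n\}.
\end{equation*}

\textbf{Step 2 - $E$ contains $G$} The integer $\lfloor2y\rfloor$ is odd exactly when $\chi(y)=1$, and $\lfloor18y\rfloor\equiv3\pmod{18}$ exactly when $\omega(y)=1$. So, by Lemma \ref{lem reached}, if $Q$ is reached then:
\begin{itemize}
\item[(a)] $2Q$ is reached if $\chi(Qx)=0$;
\item[(b)] $6Q$ is reached if $\chi(3Qx)=1$;
\item[(c)] $18Q$ is reached if $\omega(Qx)=1$.
\end{itemize}
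Let $x\in G$. We show by induction on $n$ that $2^n3^b$ is reached whenever $L_n\leq b\leq R_n$. This implies that $x\in E$. The case $n=0$ is trivial. Assume the statement for $n$, and let $L_{n+1}\leq b\leq R_{n+1}$.

If $b=R_n+2$, then $\omega(2^n3^{R_n}x)=1$ and rule (c) applies. Otherwise $L_n\leq b\leq R_n+1$, and we put $Q=2^n3^b$.

Suppose that $\chi(Qx)=0$. If $b=R_n+1$, then $\zeta(2^n3^{R_n}x)=0$ and $R_{n+1}=R_n<b$, which is false. So $b\leq R_n$ and $Q$ is reached. By (a), $2Q$ is reached.

Suppose that $\chi(Qx)=1$. If $b=L_n$, then $L_{n+1}=b+1$, which is false. So $L_n\leq b-1\leq R_n$ and $Q/3$ is reached. By (b), $2Q$ is reached. This completes the induction.

\medskip
\textbf{Step 3 - the endpoints rarely cross}
\begin{Claim}\label{claim ld}
For every $n$ we have $\Leb(\{x\in[0,1):R_n<L_n\})\leq2\left(\frac{675}{676}\right)^{n/2}$.
\end{Claim}
\begin{proof}
Define maps of $[0,1)$ by $T_L(y)=\{2\cdot3^{\chi(y)}y\}$ and $T_R(y)=\{2\cdot3^{\zeta(y)}y\}$. By \eqref{eq edges},
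\begin{equation*}
L_n=\sum_{k<n}\chi(T_L^kx),\qquad R_n=\sum_{k<n}\zeta(T_R^kx).
\end{equation*}
Put $z=\frac{12}{13}$. The map $T_L$ has four linear branches, each onto $[0,1)$, and $\chi$ is constant on each of them. So under Lebesgue measure the summands of $L_n$ are independent fair bits, and
\begin{equation}\label{eq left}
\int_0^1z^{-L_n}dx=\Big(\frac{1+z^{-1}}2\Big)^n=\Big(\frac{25}{24}\Big)^n .
\end{equation}
The map $T_R$ has the following seven linear branches.
\begin{equation*}
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccccc}
\text{domain}&[0,\frac16)&[\frac16,\frac29)&[\frac29,\frac13)&[\frac13,\frac12)&[\frac12,\frac23)&[\frac23,\frac56)&[\frac56,1)\\ \hline
\zeta&0&2&1&0&1&0&1\\
\text{slope}&2&18&6&2&6&2&6\\
\text{image}&[0,\frac13)&[0,1)&[\frac13,1)&[\frac23,1)&[0,1)&[\frac13,\frac23)&[0,1)
\end{array}
\end{equation*}
Consider the positive operator
\begin{equation*}
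\mathcal{M}f(y)=\sum_{T_R(y')=y}\frac{z^{\zeta(y')}}{2\cdot3^{\zeta(y')}}\,f(y').
\end{equation*}
By a change of variables, $\int_0^1\mathcal{M}^nf\,dy=\int_0^1z^{R_n}f\,dx$. Let $h$ equal $3$ on $[0,\frac13)$ and $4$ on $[\frac13,1)$. From the table,
\begin{align*}
\mathcal{M}h&=\frac32+\frac{z^2}6+\frac{4z}3=\frac{971}{338}<3\cdot\frac{162}{169}&&\text{on }[0,\tfrac13),\\
\mathcal{M}h&=2+\frac{z^2}6+\frac{11z}6=\frac{648}{169}=4\cdot\frac{162}{169}&&\text{on }[\tfrac13,1).
\end{align*}
Thus $\mathcal{M}h\leq\frac{162}{169}h$. Since $3\leq h\leq4$, it follows that
\begin{equation}\label{eq right}
\int_0^1z^{R_n}dx\leq\frac43\Big(\frac{162}{169}\Big)^n .
\end{equation}
Where $R_n<L_n$ we have $z^{(R_n-L_n)/2}\geq1$. The claim now follows from \eqref{eq left}, \eqref{eq right} and the Cauchy--Schwarz inequality, because $\frac{25}{24}\cdot\frac{162}{169}=\frac{675}{676}$.
\end{proof}

The numbers $2^n3^{L_n}$ and $2^n3^{R_n}$ divide $18^n$, and $\chi(y)$ and $\zeta(y)$ depend only on $\lfloor18y\rfloor$. By induction, $L_n$ and $R_n$ are constant on each interval $[k18^{-n},(k+1)18^{-n})$. So $\{R_n<L_n\}$ is a union of such intervals. Let $\mathcal{J}$ be the family of all intervals that arise in this way, for all $n$. Then $G=[0,1)\setminus\bigcup_{J\in\mathcal{J}}J$, and for $s=\frac1{4000}$,
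\begin{equation*}
\sum_{J\in\mathcal{J}}|J|^{1-s}\leq\sum_{n\geq1}2\Big(\frac{675}{676}\Big)^{n/2}18^{sn}<\infty,
\end{equation*}
since $\frac{\log18}{2000}<\frac1{676}<\log\frac{676}{675}$.

\medskip
\textbf{Step 4 - $G$ has positive measure} By Claim \ref{claim ld} and the Borel--Cantelli lemma, for almost every $x$ there is a least $n\geq0$ such that $L_k\leq R_k$ for all $k\geq n$. We claim that $L_n=R_n$. This is clear if $n=0$, and otherwise $R_{n-1}<L_{n-1}$. If $R_{n-1}\leq L_{n-1}-2$, then $R_n\leq L_{n-1}\leq L_n$. If $R_{n-1}=L_{n-1}-1$, then the $\chi$-terms in the two increments \eqref{eq edges} coincide, so again $R_n\leq L_n$. This proves the claim.

Put $b=L_n=R_n$ and $x'=\{2^n3^bx\}$. Then $L_k(x')=L_{n+k}(x)-b$ and $R_k(x')=R_{n+k}(x)-b$ for all $k$, so $x'\in G$. Thus countably many affine images of $G$ cover almost all of $[0,1)$, and $\Leb(G)>0$. We conclude that $G$ is a $\frac1{4000}$-fat subset of $E$. \hfill{$\Box$}

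\section{Proof of Theorem \ref{thm positive}}\label{sec positive}
In this section $\Psi=\{x\mapsto(x+a_j)/q_j\}_{j=1}^m$ is an integral IFS on $\R^d$ whose attractor satisfies $\dim E<d$. Let $S$ be the multiplicative semigroup generated by $1,q_1,\dots,q_m$, and let $q_*=\max_jq_j$. We first treat simplicial systems, and then deduce the general case.

\subsection{Embeddings of simplicial systems}
\begin{Proposition}\label{prop simplicial}
Let $F$ be the attractor of a simplicial IFS with ratio $\alpha$. If $\mathcal{E}(F,E)\neq\emptyset$, then $\alpha^{-b}\in S$ for some integer $b\geq1$.
\end{Proposition}

\textbf{Proof} Let $g(x)=Ax+u$ be an embedding, let $\eta$ be the natural measure on $F$, and suppose that no such $b$ exists. Let $C_0$ be as in Theorem \ref{thm baker}, and put
\begin{equation*}
\epsilon=\frac1{20(C_0+1)} .
\end{equation*}
Let $\delta$ and $\mathcal{R}_T$ be given by Lemma \ref{lem radii} for this $\epsilon$, and put $\sigma=\min\{\epsilon,\delta\}/(2d)$. We work with a large integer $\ell$, and write
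\begin{equation*}
T=\alpha^{-\ell},\qquad H=\lfloor T^\sigma\rfloor,\qquad M=\lfloor T^{2\epsilon}\rfloor .
\end{equation*}
Implied constants depend only on the two systems and on $g$.

\medskip
\textbf{Step 1 - choosing the scale}
\begin{Claim}\label{claim scale}
There are infinitely many $\ell$ such that
\begin{equation}\label{eq dioph}
|\log(Q\alpha^b)|>T^{-1/3}\qquad\text{for all }Q\in S\text{ and all integers }1\leq b\leq T^{3\epsilon}.
\end{equation}
\end{Claim}
\begin{proof}
Otherwise, for every large $\ell$ there is a pair $(Q_\ell,b_\ell)$ violating \eqref{eq dioph}. Consider
\begin{equation*}
\Lambda_\ell=b_{\ell+1}\log Q_\ell-b_\ell\log Q_{\ell+1}=b_{\ell+1}\log(Q_\ell\alpha^{b_\ell})-b_\ell\log(Q_{\ell+1}\alpha^{b_{\ell+1}}).
\end{equation*}
The second expression shows that $|\Lambda_\ell|=O(T^{3\epsilon-1/3})$. Since $\log Q_\ell=O(b_\ell)$, the first expression is a linear form in the $\log q_j$ with integer coefficients of size $O(T^{6\epsilon})$. As $3\epsilon+6C_0\epsilon<\frac13$, Theorem \ref{thm baker} gives $\Lambda_\ell=0$ for all large $\ell$. So the sequence $(\log Q_\ell)/b_\ell$ is eventually constant. It converges to $\log(1/\alpha)$, and therefore $\alpha^{-b_\ell}=Q_\ell\in S$ for large $\ell$. This contradicts our assumption.
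\end{proof}

From now on $\ell$ is large and satisfies \eqref{eq dioph}.

\medskip
\textbf{Step 2 - every path is regular half of the time} For $k\geq0$ put
\begin{equation*}
S_k=S\cap[T^{k+1/2},\,q_*T^{k+1/2}).
\end{equation*}
We say that $Q\in S_k$ is \emph{regular} if
\begin{equation*}
QT^{-k}\|A^{\top}w\|\notin\mathcal{R}_T\qquad\text{for all }w\in\Z^d\text{ with }0<\|w\|_\infty<H .
\end{equation*}
If $Q\in S_k$ is not regular, then $QT^{-k-1/2}$ lies in the union of the sets $T^{-1/2}\|A^\top w\|^{-1}\mathcal{R}_T$ over these $w$. This union does not depend on $k$. By Lemma \ref{lem radii}, it is covered by at most $(2H)^dT^\epsilon\leq M$ intervals, each of length at most $\|A^{-1}\|T^{-1/2}\leq T^{-1/3}$.

A \emph{path} is a sequence $Q_0,\dots,Q_{2M-1}$ with $Q_k\in S_k$ and $Q_{k+1}/Q_k\in S$. We claim that at least $M$ terms of every path are regular. If not, there are $k<k'$ such that $Q_kT^{-k-1/2}$ and $Q_{k'}T^{-k'-1/2}$ lie in the same interval of the cover. Both numbers are at least $1$, so their logarithms differ by at most $T^{-1/3}$. That is,
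\begin{equation*}
\Big|\log\Big(\frac{Q_{k'}}{Q_k}\,\alpha^{(k'-k)\ell}\Big)\Big|\leq T^{-1/3}.
\end{equation*}
Since $Q_{k'}/Q_k\in S$ and $(k'-k)\ell\leq2M\ell\leq T^{3\epsilon}$, this contradicts \eqref{eq dioph}.

\medskip
\textbf{Step 3 - an estimate at regular times} Let $X$ be the image of $E$ in the torus $\R^d/\Z^d$. Since $\ubd E=\dim E<d$, there is $\kappa>0$ with $\Leb(X^{(\rho)})=O(\rho^\kappa)$. Put $c=\sigma\kappa/2$. For $Q\in S_k$, let $\Omega(k,Q)$ be the union of those cylinders of $F$ of generation $(k+1)\ell$ that contain a point $x$ with $Qg(x)\in X$ modulo $\Z^d$.

\begin{Claim}\label{claim regular}
If $Q\in S_k$ is regular and $Z$ is a cylinder of $F$ of generation $k\ell$, then
\begin{equation*}
\eta(Z\cap\Omega(k,Q))\leq T^{-c}\,\eta(Z).
\end{equation*}
\end{Claim}
\begin{proof}
Let $\nu$ be the distribution of $Qg(x)$ modulo $\Z^d$, where $x$ is distributed according to $\eta$ conditioned on $Z$. The map $x\mapsto Qg(x)$ sends each cylinder of generation $(k+1)\ell$ to a set of diameter $O(T^{-1/2})$, and this is less than $1/H$. So it suffices to show that $\nu(X^{(1/H)})\leq T^{-c}$.

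The cylinder map defining $Z$ has linear part $T^{-k}O$ for an orthogonal matrix $O$. Hence, for $w\in\Z^d$,
\begin{equation*}
|\hat\nu(w)|=\big|\hat\eta(QT^{-k}O^\top A^\top w)\big| .
\end{equation*}
For $0<\|w\|_\infty<H$, the frequency on the right has norm $QT^{-k}\|A^\top w\|\leq T$. This norm is not in $\mathcal{R}_T$, because $Q$ is regular. Thus $|\hat\nu(w)|\leq T^{-\delta}$, and
\begin{equation*}
\sum_{\|w\|_\infty<H}|\hat\nu(w)|\leq1+(2H)^dT^{-\delta}\leq2 .
\end{equation*}

Let $K_H$ be the $d$-dimensional Fej\'er kernel. It is a non-negative trigonometric polynomial with frequencies $\|w\|_\infty<H$ and coefficients in $[0,1]$, and its integral over $B(0,1/H)$ is at least a constant $c_d>0$. Therefore $1_{X^{(1/H)}}\leq c_d^{-1}\,1_{X^{(2/H)}}*K_H$. Integrating against $\nu$ gives
\begin{equation*}
\nu(X^{(1/H)})\leq c_d^{-1}\Leb(X^{(2/H)})\sum_{\|w\|_\infty<H}|\hat\nu(w)| .
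\end{equation*}
The right hand side is at most a constant times $H^{-\kappa}$, and so at most $T^{-c}$ when $\ell$ is large.
\end{proof}

\textbf{Step 4 - summing over paths} For any path and any $n$, the set $\bigcap_{k<n}\Omega(k,Q_k)$ is a union of cylinders of generation $n\ell$. So Claim \ref{claim regular} can be applied successively, and by Step 2,
\begin{equation}\label{eq one path}
\eta\Big(\bigcap_{k<2M}\Omega(k,Q_k)\Big)\leq T^{-cM}.
\end{equation}

On the other hand, every $x\in F$ lies in such an intersection. Indeed, put $y_0=g(x)\in E$. Since $E=\bigcup_j\psi_j(E)$, we can choose $j_1,j_2,\dots$ so that $y_t=q_{j_t}y_{t-1}-a_{j_t}\in E$ for all $t\geq1$. Then $q_{j_1}\cdots q_{j_t}\,g(x)\in X$ modulo $\Z^d$ for all $t$. Let $Q_k$ be the first of the products $q_{j_1}\cdots q_{j_t}$ that is at least $T^{k+1/2}$. This defines a path, and $x\in\Omega(k,Q_k)$ for every $k$.

The first term of a path and all its successive quotients lie in $S\cap[1,q_*T]$. This set has at most $(1+\log_2(q_*T))^m$ elements. Summing \eqref{eq one path} over all paths, we get
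\begin{equation*}
1=\eta(F)\leq\Big(\big(1+\log_2(q_*T)\big)^{2m}\,T^{-c}\Big)^M .
\end{equation*}
This is false for large $\ell$, and the Proposition follows. \hfill{$\Box$}

\subsection{The general case}
\textbf{Proof of Theorem \ref{thm positive}} We pass to subsystems with a uniform ratio, in the manner of \cite{FHR}. Since $F$ is not contained in a hyperplane, it contains $d+1$ affinely independent points. Choose pairwise disjoint balls $B_0,\dots,B_d$ centred at these points, so small that no hyperplane meets all of them. Choose cylinder maps $h_0,\dots,h_d$ of $\Phi$, of positive generation, with $h_k(F)\subseteq B_k$. Let $\gamma$ be the product of their contraction ratios.

Fix $i$ and an integer $n\geq0$. With indices taken modulo $d+1$, put
\begin{equation*}
f_k=h_k\circ h_{k+1}\circ\dots\circ h_{k+d}\circ\phi_i^n\qquad(0\leq k\leq d).
\end{equation*}
These maps have the common ratio $\gamma\alpha_i^n$. Their attractor $F'$ is contained in $F$, and $f_k(F')\subseteq B_k$. So they form a simplicial IFS, and $\mathcal{E}(F',E)\neq\emptyset$. By Proposition \ref{prop simplicial},
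\begin{equation}\label{eq cone}
\log\frac1\gamma+n\log\frac1{\alpha_i}\in\mathcal{C}:=\Big\{\sum_{j=1}^mt_j\log q_j:\ t_j\in\Q,\ t_j\geq0\Big\}\qquad\text{for all }n\geq0 .
\end{equation}

In particular, $\log(1/\gamma)$ and $\log(1/\alpha_i)$ lie in the finite dimensional $\Q$-vector space $V$ spanned by the $\log q_j$. Suppose that $\log(1/\alpha_i)\notin\mathcal{C}$. By Farkas' lemma over $\Q$, some $\Q$-linear map $V\to\Q$ is non-negative on $\mathcal{C}$ and negative at $\log(1/\alpha_i)$. This contradicts \eqref{eq cone} for large $n$. Hence $\log(1/\alpha_i)\in\mathcal{C}$. Since $\beta_j=1/q_j$, this is \eqref{eq relation}. \hfill{$\Box$}

\end{document}
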